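# Almost every measure-preserving transformation is Bernoulli, and a counterexample to Darji's decomposition problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, outside a Haar null set, every measure-preserving transformation of a standard probability space is isomorphic to the Bernoulli shift of infinite entropy. Likewise, almost every unitary operator on $\ell^2$ is a bilateral shift of infinite multiplicity. So each of these groups has a single conjugacy class whose complement is Haar null. We also answer Darji's question whether every uncountable Polish group is the union of a meager set and a Haar null set. The answer is no, even for closed subgroups of $S_\infty$.

## 1. Introduction

Let $G$ be a Polish group. Following Christensen [3], a subset of $G$ is *Haar null* if it lies in a Borel set $B$ for which some Borel probability measure $\mu$ satisfies $\mu(gBh)=0$ for all $g,h\in G$. Haar null sets form a $\sigma$-ideal. In a locally compact group they are the sets of Haar measure zero. A property holds for *almost every* element if it fails only on a Haar null set.

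### The random automorphism

Darji, Elekes, Kalina, Kiss and Vidnyánszky [5] began a systematic study of the conjugacy class of almost every automorphism of a structure. Their aim was a measure-theoretic counterpart of the theory of generic automorphisms of Truss and Kechris–Rosendal. The main previous results are these.

* $S_\infty$ has exactly $\aleph_0$ conjugacy classes that are not Haar null, and they contain almost every permutation (Dougherty–Mycielski [8]). The same holds for $\mathrm{Homeo}^+([0,1])$ [6].
* The automorphism groups of $(\mathbb Q,<)$ and of the random graph have continuum many such classes [7].
* A closed subgroup of $S_\infty$ has finite algebraic closures if and only if almost every element has finitely many finite orbits [5].
* In the unitary group of $\ell^2$, every conjugacy class is Haar null, except possibly those of the bilateral shifts of multiplicity $1,2,\dots,\infty$ [6]. This does not decide whether any class is non-null, or whether the union of the null classes is null.

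The direct analogue of a generic automorphism is a conjugacy class containing almost every element. No non-locally compact example was known. More generally, [5, Table 1] leaves open whether finitely many classes can contain almost every element of a non-locally compact Polish group. We show that two classical groups are examples.

Let $\mathrm{Aut}(X,\lambda)$ be the group of invertible measure-preserving transformations of a standard nonatomic probability space, modulo null sets, with the weak topology.

**Theorem A.** *Almost every $T\in\mathrm{Aut}(X,\lambda)$ is isomorphic to the Bernoulli shift of infinite entropy, that is, to the shift on $([0,1],\mathrm{Leb})^{\mathbb Z}$.*

The Baire category picture is very different. The generic transformation is weakly mixing but not mixing (Halmos [13], Rokhlin [19]). Moreover, no comeager set of transformations can be classified up to isomorphism by countable structures (Foreman–Weiss [11]). By Theorem A, only one isomorphism type remains after a Haar null set is removed. I know of no earlier result even on the mixing properties of almost every transformation.

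Let $\mathcal U(H)$ be the unitary group of a separable infinite-dimensional complex Hilbert space, with the strong operator topology.

**Theorem B.** *Almost every element of $\mathcal U(H)$ is unitarily equivalent to the bilateral shift of infinite multiplicity.*

If $G$ is either of these groups, then $G\times\mathbb Z/n\mathbb Z$ has exactly $n$ non-null classes, and they contain almost every element. This fills the open non-locally compact entry of [5, Table 1] for every $n\ge1$.

### Darji's problem

Darji asked whether every uncountable Polish group is the union of a meager set and a Haar null set; see [5, Question 1.5], [9, §5.4] and [15]. The answer is classically yes for locally compact groups. Cohen and Kallman [4] obtained decompositions for many other groups, including $\mathcal U(H)$. Further automorphism and homeomorphism groups were treated in [5, 6].

Elekes and Nagy [9] showed that the problem is equivalent to Banakh's question [1] whether every countable subset of an uncountable Polish group lies in a Haar null $G_\delta$ set. Haar null sets without such a hull were known among Borel sets [10] and $F_\sigma$ sets [1], but not among countable sets. We answer both questions negatively.

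**Theorem C.** *There is an uncountable closed subgroup $G$ of $S_\infty$ such that for every compact $K\subseteq G$ and every comeager $B\subseteq G$ there are $g,h\in G$ with $gKh\subseteq B$. Consequently:*

1. *every Haar null subset of $G$ is meager;*
2. *$G$ is not the union of a meager set and a Haar null set;*
3. *no countable dense subset of $G$ lies in a Haar null $G_\delta$ set.*

### Method

For Theorems A and B we build a random automorphism $p$ by a back-and-forth construction, an idea from [8] and [5]. The difficulty is to control all iterates of $hp$, for an arbitrary $h$ that the construction does not know.

We do this by comparing consecutive finite approximations of $hp$. In Theorem A they are Markov chains. A forward step makes the new chain project almost exactly onto the old one, and a backward step does the same for the time-reversed chains. Both steps are small in Ornstein's $\bar d$ metric. In Theorem B, resolvents of finite-dimensional compressions play the same role.

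The proof of Theorem C, in Section 5, is independent of the rest.

## 2. A criterion

The following lemma is the standard infinite convolution argument for Haar null sets; compare [3, 9].

**Lemma 1.** *Let $C$ be a conjugacy class of a Polish group $G$. Suppose that for every identity neighborhood $O$ and every $\varepsilon>0$ there is a Borel probability measure $\mu$, with compact support contained in $O$, such that*
$$\mu\{p: hp\notin C\}\le\varepsilon\qquad\text{for all }h\in G.$$
*Then $G\setminus C$ is Haar null.*

*Proof.* The class $C$ is Borel, being an orbit of a continuous Polish group action [14, 15.14]. Fix a complete compatible metric $d$. Recursively choose measures $\mu_n$ as in the hypothesis, with $\varepsilon=1/n$. By compactness, their supports $K_n$ can be taken so close to the identity that
$$d(x,xk)\le2^{-n}\qquad(x\in K_1\cdots K_{n-1},\ k\in K_n).$$
Let the $p_n$ be independent with laws $\mu_n$. Then $p=\lim_n p_1\cdots p_n$ exists.

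Fix $g,h\in G$ and $n$. We can write $gph=up_nv$, where $u$ and $v$ depend only on the $p_j$ with $j\ne n$. This element is conjugate to $vup_n$, so Fubini's theorem gives $\mathbb P(gph\notin C)\le1/n$. As $n$ is arbitrary, the law of $p$ witnesses that $G\setminus C$ is Haar null. ∎

We construct the required measures in stages. At each stage we choose uniformly from a finite list determined by the earlier choices. The space of all sequences of choices is compact. So if the resulting group element depends continuously on the choices, its law has compact support.

## 3. Proof of Theorem A

### 3.1. Facts from Ornstein theory

A *process* means a stationary process indexed by $\mathbb Z$ with a finite alphabet. Its entropy in bits is denoted by $\operatorname{ent}$. It is *Bernoulli* if its shift system is isomorphic to a Bernoulli shift, possibly the trivial one.

For processes $Y,Z$ on an alphabet $A$, let $\bar d(Y,Z)$ be the minimum of $\mathbb P(Y_0\ne Z_0)$ over all stationary couplings. This is a metric on laws of processes, with the following elementary properties (see [20]).

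* It is unchanged by reversing time in both processes. It does not increase when a map of alphabets is applied to both.
* It is lower semicontinuous under convergence of finite-dimensional distributions. (Take a limit of couplings.)
* If some coupling of $(Y_t)_{t\ge0}$ and $(Z_t)_{t\ge0}$ has $\mathbb P(Y_t\ne Z_t)\le c$ for all $t\geq 0$, then $\bar d(Y,Z)\le c$. (Average its shifts.)
* By Fano's inequality,
$$|\operatorname{ent}Y-\operatorname{ent}Z|\le1+\bar d(Y,Z)\log_2|A|.\tag{1}$$

We use three classical theorems.

**(O1)** Mixing finite-state Markov chains are Bernoulli [12], and factors of Bernoulli shifts are Bernoulli [17].

**(O2)** A $\bar d$-limit of Bernoulli processes on a fixed finite alphabet is Bernoulli [18].

**(O3)** Suppose that the $\sigma$-algebra of $X$ is generated by an increasing sequence of $T$-invariant $\sigma$-algebras, on each of which $T$ is a Bernoulli shift of finite entropy. If $T$ has infinite entropy, then it is isomorphic to the shift on $([0,1],\mathrm{Leb})^{\mathbb Z}$ [16].

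### 3.2. Approximate projections of Markov chains

All our chains are stationary and give positive mass to every state. Let $Z$ be a chain with marginal $m$ and transition matrix $P$, and let $0<\delta\le1$. Call $Z$ *$(r,\delta)$-mixing* if
$$P^r(a,a')\ge\delta\, m(a')\qquad\text{for all }a,a'.$$
Such a chain is mixing. The condition says that $\mathbb P(Z_0=a,Z_r=a')\ge\delta m(a)m(a')$, so it is invariant under time reversal.

Write $\|\nu-\nu'\|=\max_S|\nu(S)-\nu'(S)|$ for total variation distance.

**Lemma 2.** *Let $Z$ be an $(r,\delta)$-mixing chain on $A$ with marginal $m$ and transition matrix $P$. Let $Y$ be a chain on $B$ with marginal $m'$ and transition matrix $Q$. Let $\pi:B\to A$ satisfy $\pi_*m'=m$. Suppose that a stochastic $A\times B$ matrix $L$ satisfies*
$$mL=m',\qquad \pi_*L(a,\cdot)=P(a,\cdot),\qquad \|Q(b,\cdot)-L(\pi b,\cdot)\|\le\eta$$
*for all $a\in A$ and $b\in B$. Then:*

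1. *$\bar d(\pi Y,Z)\le2r\eta/\delta$;*
2. *if $(r+1)\eta\le\frac\delta2\min m'$, then $Y$ is $(r+1,\delta/2)$-mixing;*
3. *$\operatorname{ent}Y\ge-\log_2(\eta+\max m'/\min m)$.*

*Proof.* Put $Q_0(b,\cdot)=L(\pi b,\cdot)$. The $Q_0$-chain started at $b$ projects under $\pi$ to the $P$-chain started at $\pi b$. Coupling one step at a time shows that the laws of the first $s$ steps of the $Q$-chain and the $Q_0$-chain from $b$ differ by at most $s\eta$.

(1) Start with $Z_0=\pi Y_0$, and couple the chains $r$ steps at a time. Suppose that $(Y_{kr},Z_{kr})=(b,a)$.

If $\pi b=a$, couple the next $r$ steps so that $\pi Y$ and $Z$ agree on all of them with probability at least $1-r\eta$.

If $\pi b\ne a$, note that $P^r(\pi b,\cdot)$ and $P^r(a,\cdot)$ both dominate $\delta m$. Hence $\|\pi_*Q^r(b,\cdot)-P^r(a,\cdot)\|\le1-\delta+r\eta$. Couple the next $r$ steps so that $\pi Y$ and $Z$ disagree at the last of them with at most this probability.

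The numbers $u_k=\mathbb P(\pi Y_{kr}\ne Z_{kr})$ then satisfy
$$u_0=0,\qquad u_{k+1}\le(1-\delta)u_k+r\eta.$$
So $u_k\le r\eta/\delta$. At every time, the probability of disagreement is at most $r\eta/\delta+r\eta\le2r\eta/\delta$.

(2) We have
$$Q_0^{r+1}(b,b')=\sum_aP^r(\pi b,a)L(a,b')\ge\delta m'(b').$$
Therefore $Q^{r+1}(b,b')\ge\delta m'(b')-(r+1)\eta\ge\frac\delta2m'(b')$.

(3) The identity $mL=m'$ gives $L(a,b')\le m'(b')/m(a)$. So every entry of $Q$ is at most $\eta+\max m'/\min m$. The claim follows because $\operatorname{ent}Y$ is an average of the entropies of the rows of $Q$. ∎

### 3.3. Random partitions

Take $X=[0,1)$ with Lebesgue measure, and let $\mathcal D_n$ be its partition into $2^n$ dyadic intervals. We regard finite partitions as maps from $X$ to finite sets, and we ignore null sets.

**Lemma 3.** *Let $\beta:X\to A$ be a finite partition, $R$ a stochastic $A\times B$ matrix, and $N\ge1$. There are maps $\beta^1,\dots,\beta^N:X\to B$, each with conditional law $R(a,\cdot)$ on $\{\beta=a\}$, with the following property. For every measurable $S\subseteq X$, every $b\in B$ and every $t>0$, at most $t^{-2}$ indices $i$ satisfy*
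$$\Big|\lambda(\{\beta^i=b\}\cap S)-\sum_aR(a,b)\,\lambda(\{\beta=a\}\cap S)\Big|>t.$$

*Proof.* Since $\lambda$ is nonatomic, we can take the $\beta^i$ conditionally independent given $\beta$. For fixed $b$, the functions $1_{\{\beta^i=b\}}-R(\beta(\cdot),b)$ are then pairwise orthogonal in $L^2$ and have norm at most $1$. Apply Bessel's inequality to $1_S$. ∎

A *matching* is a pair of finite partitions $\alpha,\beta:X\to A$ with the same strictly positive distribution. An automorphism $p$ *extends* it if $p\{\alpha=a\}=\{\beta=a\}$ for all $a$.

Given $h\in\mathrm{Aut}(X,\lambda)$, let $Z(\alpha,\beta,h)$ be the stationary Markov chain with
$$\mathbb P(Z_0=a,\ Z_1=a')=\lambda(\beta=a,\ \alpha\circ h=a').$$
Two facts follow directly from this definition.

**(M1)** If $p$ extends the matching and $T=hp$, then $(Z_0,Z_1)$ has the law of $(\alpha,\alpha\circ T)$.

**(M2)** The chain $Z(\beta,\alpha,h^{-1})$ is the time reversal of $Z(\alpha,\beta,h)$.

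### 3.4. The measure

Fix $O$ and $\varepsilon$ as in Lemma 1. We construct random matchings $\alpha_n,\beta_n:X\to A_n$, with distributions $m_n$. The construction makes no reference to $h$.

**Stage 0.** Choose a finite partition $\alpha_0:X\to A_0$ with strictly positive distribution $m_0$, and $\gamma\in(0,1/2)$, such that $O$ contains every $p$ satisfying
$$\lambda\big(p\{\alpha_0=a\}\,\triangle\,\{\alpha_0=a\}\big)\le2\gamma\qquad\text{for all }a.$$
Put
$$R(a,b)=(1-2\gamma)1_{a=b}+2\gamma m_0(b),\qquad t_0=\gamma(\min m_0)^2.$$
Apply Lemma 3 to $\alpha_0$ and $R$, with $N\ge2|A_0|^2/(\varepsilon t_0^2)$. Choose $\beta_0$ uniformly among the $N$ resulting maps.

This map has distribution $m_0$, and $\lambda(\beta_0\ne\alpha_0)\le2\gamma$. Hence every extension of $(\alpha_0,\beta_0)$ lies in $O$. Put $\delta_n=2^{-n}\gamma$.

**Stage $n+1$, for $n$ even.** Fix, as a function of the earlier choices, a partition $\alpha_{n+1}:X\to A_{n+1}$ that refines $\alpha_n$ and $\mathcal D_n$, has cells of positive measure, and satisfies
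$$\max m_{n+1}\le2^{-n-1}\min m_n.\tag{2}$$
Let $\pi:A_{n+1}\to A_n$ be the map with $\pi\alpha_{n+1}=\alpha_n$. Fix $\eta>0$ such that
$$\eta\le2^{-n-1},\qquad (n+2)\eta\le\delta_{n+1}\min m_{n+1},\qquad \frac{2(n+1)\eta}{\delta_n}\le\frac{2^{-n}}{|A_n|}.\tag{3}$$
Put
$$R(a,b)=1_{\pi b=a}\,\frac{m_{n+1}(b)}{m_n(a)},\qquad t_{n+1}=\frac{\eta\min m_{n+1}}{|A_{n+1}|}.$$
Apply Lemma 3 to $\beta_n$ and $R$, with $N\ge2^{n+2}|A_{n+1}|^2/(\varepsilon t_{n+1}^2)$. Choose $\beta_{n+1}$ uniformly among the resulting maps. It has distribution $m_{n+1}$ and satisfies $\pi\beta_{n+1}=\beta_n$.

**Stage $n+1$, for $n$ odd.** Do the same with $\alpha$ and $\beta$ interchanged.

Both sequences $(\alpha_n)$ and $(\beta_n)$ are increasing, and both generate the measure algebra. The assignments $\{\alpha_n=a\}\mapsto\{\beta_n=a\}$ are compatible and preserve measure. So there is a unique $p\in\mathrm{Aut}(X,\lambda)$ extending all the matchings.

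The image under $p$ of a dyadic interval is determined by finitely many choices. Hence $p$ depends continuously on the choices, and its law has compact support contained in $O$.

### 3.5. The approximating chains

Fix any $h\in\mathrm{Aut}(X,\lambda)$. Put $T=hp$ and $Z^n=Z(\alpha_n,\beta_n,h)$.

Call stage 0 *good* if $Z^0$ is $(1,\gamma)$-mixing. For $S=\{\alpha_0\circ h=a'\}$, the sum in Lemma 3 is at least $2\gamma m_0(b)m_0(a')$. By the choice of $t_0$ and a union bound over $(b,a')$, stage 0 is good with probability at least $1-\varepsilon/2$.

For even $n$, put
$$L(a,b')=\frac{\lambda(\beta_n=a,\ \alpha_{n+1}\circ h=b')}{m_n(a)}.$$
Call stage $n+1$ *good* if, for all $b,b'\in A_{n+1}$,
$$\big|\lambda(\beta_{n+1}=b,\ \alpha_{n+1}\circ h=b')-m_{n+1}(b)L(\pi b,b')\big|\le t_{n+1}.\tag{4}$$
The sets $S=\{\alpha_{n+1}\circ h=b'\}$ are determined before $\beta_{n+1}$ is chosen. So by Lemma 3, conditionally on the earlier choices, this stage fails to be good with probability at most $2^{-n-2}\varepsilon$.

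For odd $n$, use the same definition and estimate with $(\beta,\alpha,h^{-1})$ in place of $(\alpha,\beta,h)$.

Thus all stages are good with probability at least $1-\varepsilon$. Assume from now on that they are. We claim that, for all $n$,
$$Z^n\text{ is }(n+1,\delta_n)\text{-mixing},\qquad \bar d(\pi Z^{n+1},Z^n)\le\frac{2^{-n}}{|A_n|},\qquad \operatorname{ent}Z^{n+1}\ge n.\tag{5}$$

The first assertion holds for $n=0$. Suppose it holds for some even $n$. The matrix $L$ satisfies $m_nL=m_{n+1}$, and its rows project to the rows of the transition matrix of $Z^n$. By (4), the transition matrix $Q$ of $Z^{n+1}$ satisfies
$$|Q(b,b')-L(\pi b,b')|\le\eta/|A_{n+1}|.$$
So Lemma 2 applies with $r=n+1$ and $\delta=\delta_n$. Together with (2) and (3), it gives the last two assertions for $n$ and the first for $n+1$.

For odd $n$, the same argument applies to the time-reversed chains, by (M2). All three assertions are invariant under time reversal. This proves (5).

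### 3.6. Passing to the limit

Let $W^n$ be the process $(\alpha_n\circ T^j)_{j\in\mathbb Z}$ on $(X,\lambda)$. For $k\ge n$, let $Z^{k,n}$ be the image of $Z^k$ under the projection $A_k\to A_n$. By (5) and (O1), each $Z^{k,n}$ is Bernoulli.

We first show that $Z^{k,n}\to W^n$ in finite-dimensional distributions as $k\to\infty$. Let $E_k$ be conditional expectation given $\alpha_k$, and let $Uf=f\circ T$. Identify functions on $A_k$ with $\alpha_k$-measurable functions on $X$. By (M1), the transition operator of $Z^k$ is $E_kU$. Thus, for functions $f_0,\dots,f_s$ on $A_n$,
$$\mathbb E\prod_{j=0}^sf_j(Z^{k,n}_j)=\int f_0\,E_kU\Big(f_1\,E_kU\big(\cdots E_kUf_s\big)\Big)\,d\lambda.$$
The $f_j$ are bounded, and $E_k$ tends strongly to the identity on $L^2$. So the right side tends to $\int\prod_j f_j\circ T^j\,d\lambda$, as required.

By (5), $\bar d(Z^{k+1,n},Z^{k,n})\le2^{-k}/|A_k|\le 2^{-k}/|A_n|$. The triangle inequality and lower semicontinuity now give
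$$\bar d(W^n,Z^{k,n})\le2^{1-k}/|A_n|.\tag{6}$$
Hence $W^n$ is Bernoulli, by (O2).

For $n\ge1$, take $k=n$ in (6). Then (1) and (5) give
$$\operatorname{ent}W^n\ge\operatorname{ent}Z^n-2\ge n-3.$$
So $T$ has infinite entropy. The factors generated by the $W^n$ increase and generate the whole $\sigma$-algebra. By (O3), $T$ is isomorphic to the Bernoulli shift of infinite entropy.

For each $h$, this holds with probability at least $1-\varepsilon$. Lemma 1 now proves Theorem A. ∎

## 4. Proof of Theorem B

### 4.1. Two estimates

Let $J_1,\dots,J_N$ be isometries from a Hilbert space into $H$, with pairwise orthogonal ranges. Let $W$ be a contraction from $H$ to a Hilbert space of dimension $d$. Comparison with the Hilbert–Schmidt norm gives $\sum_i\|WJ_i\|^2\le\|W\|_{HS}^2\le d$. So for a uniformly random index $i$,
$$\mathbb P(\|WJ_i\|>\eta)\le\frac d{N\eta^2}.\tag{7}$$

The next lemma replaces Lemma 2.

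**Lemma 4.** *Let $C'$ be a contraction on a Hilbert space, $P$ an orthogonal projection, and $C=PC'P$. Suppose that $R(z)=(1-zC)^{-1}$ exists and has norm at most $M$ for all $|z|\le1$. Suppose also that*
$$\|C'(1-P)\|\le\eta\quad\text{or}\quad\|(1-P)C'\|\le\eta,\qquad\text{where }\eta\le\frac1{2(M+1)}.$$
*Then, for all $|z|\le1$, the inverse $R'(z)=(1-zC')^{-1}$ exists and has norm at most $2(M+1)$. Moreover, both*
$$P\big(R'(z)-R(z)\big)P\qquad\text{and}\qquad(1-P)\big(R'(z)-1\big)(1-P)$$
*have norm at most $2\eta(M+1)^2$.*

*Proof.* By taking adjoints, we may assume that $\|C'(1-P)\|\le\eta$. Put $D=C'P$ and $S=1+zDR(z)$.

The operator $R(z)$ commutes with $P$, and we have $DP=D$, $PD=C$ and $D^2=DC$. Multiplying out gives
$$S=(1-zD)^{-1},\qquad PSP=PR(z)P,\qquad S(1-P)=1-P.$$
Also $\|S\|\le M+1$ and $\|C'-D\|\le\eta$. By the Neumann series, $R'(z)$ exists and has norm at most $2(M+1)$. Finally, $R'(z)-S=zR'(z)(C'-D)S$ has norm at most $2\eta(M+1)^2$. ∎

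### 4.2. The measure

Fix $O$ and $\varepsilon$ as in Lemma 1, and an orthonormal basis $e_0,e_1,\dots$ of $H$. Choose a nonzero finite-dimensional subspace $H_0\subseteq H$ and $\theta\in(0,\pi/2)$ such that $O$ contains every unitary $p$ with $\|(p-1)|_{H_0}\|\le\theta$. Put
$$c=\frac{1+\cos\theta}2,\qquad M_0=\frac1{1-c},\qquad M_{n+1}=2(M_n+1),\qquad\eta_n=\frac{2^{-n-4}}{(M_n+1)^2}.$$

Take an auxiliary Hilbert space
$$E=E_0\oplus F_0\oplus F_1\oplus\cdots,\qquad\dim E_0=\dim H_0,\quad\dim F_n=n+1.$$
Put $E_{n+1}=E_n\oplus F_n$, and let $P_n$ be the orthogonal projection onto $E_n$. We construct increasing sequences of isometries $\alpha_n,\beta_n:E_n\to H$. The sizes $N$ of the lists are specified below.

**Stage 0.** Let $\alpha_0$ map $E_0$ onto $H_0$. Take isometries $J_1,\dots,J_N:E_0\to H$ whose ranges are orthogonal to each other and to $H_0$. Choose $i$ uniformly and put
$$\beta_0=(\cos\theta)\alpha_0+(\sin\theta)J_i.$$
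Then $\beta_0$ is an isometry and $\|\beta_0-\alpha_0\|\le\theta$.

**Stage $n+1$, for $n$ even.** Extend $\alpha_n$ to an isometry $\alpha_{n+1}$ whose range contains $e_0,\dots,e_n$. Take isometries $J_1,\dots,J_N:F_n\to H$ whose ranges are orthogonal to each other and to $\beta_n(E_n)$. Choose $i$ uniformly and put $\beta_{n+1}=\beta_n\oplus J_i$.

**Stage $n+1$, for $n$ odd.** Do the same with $\alpha$ and $\beta$ interchanged.

In the limit we obtain unitaries $\alpha,\beta:E\to H$. Put $p=\beta\alpha^*$. Each vector $pe_j$ is determined by finitely many choices. So the law of $p$ has compact support, and by stage 0 this support lies in $O$.

For $h\in\mathcal U(H)$, the operator $hp$ is unitarily equivalent to $V=\alpha^*h\beta$. Put $C_n=P_nVP_n$. If $J_i$ denotes the isometry chosen at the relevant stage, then
$$\begin{aligned}
\|C_0\|&\le\cos\theta+\|\alpha_0^*hJ_i\|,\\
\|C_{n+1}(1-P_n)\|&=\|\alpha_{n+1}^*hJ_i\|&&(n\text{ even}),\\
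\|(1-P_n)C_{n+1}\|&=\|\beta_{n+1}^*h^*J_i\|&&(n\text{ odd}).
\end{aligned}$$
In each line, the contraction multiplying $J_i$ is determined before $i$ is chosen. By (7), we can therefore fix the list sizes, independently of $h$, so that the following event has probability at least $1-\varepsilon$:
$$\|C_0\|\le c,\qquad\min\big\{\|C_{n+1}(1-P_n)\|,\ \|(1-P_n)C_{n+1}\|\big\}\le\eta_n\quad\text{for all }n.\tag{8}$$

### 4.3. The spectrum

Assume (8). By Lemma 4 and induction, $\|(1-zC_k)^{-1}\|\le M_k$ for all $k$ and all $|z|\le1$. For $v\in E$, the function
$$f_{k,v}(z)=\langle(1-zC_k)^{-1}v,v\rangle$$
is continuous on the closed unit disc. Lemma 4 gives, on that disc,
$$|f_{k+1,v}-f_{k,v}|\le2^{-k-3}\|v\|^2\qquad(v\in E_k),\tag{9}$$
$$\big|f_{k+1,v}-\|v\|^2\big|\le2^{-k-3}\|v\|^2\qquad(v\in F_k).\tag{10}$$

Let $v\in\bigcup_nE_n$. By (9), the functions $f_{k,v}$ converge uniformly on the closed disc to a continuous function $f_v$. Since $C_k\to V$ strongly, the power series expansion shows that $f_v(z)=\langle(1-zV)^{-1}v,v\rangle$ for $|z|<1$.

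Let $\sigma_v$ be the spectral measure of $v$ for $V$. Then
$$2\operatorname{Re}f_v(z)-\|v\|^2=\int_{\mathbb T}\operatorname{Re}\frac{1+zw}{1-zw}\,d\sigma_v(w)\qquad(|z|<1).$$
The right side is the Poisson integral of $\sigma_v$ at $\bar z$. It follows that $\sigma_v$ has the continuous density $2\operatorname{Re}f_v(\bar w)-\|v\|^2$ with respect to normalized Lebesgue measure. These vectors $v$ are dense in $E$, so $V$ has purely absolutely continuous spectrum.

If $v\in F_n$, then (9) and (10) give $|f_v-\|v\|^2|\le\|v\|^2/4$. So the density of $\sigma_v$ is everywhere at least $\|v\|^2/2$.

By the spectral theorem, we may represent $V$ as multiplication by $w$ on a direct integral $\int_{\mathbb T}^\oplus H_w\,dw$. The density of $\sigma_v$ is then $\|v(w)\|^2$. Choosing representatives for a basis of $F_n$ defines linear maps $F_n\to H_w$, $v\mapsto v(w)$. For almost every $w$, the inequality $\|v(w)\|^2\ge\|v\|^2/2$ holds on a countable dense subset of $F_n$, and hence on all of $F_n$. Therefore $\dim H_w\ge n+1$ almost everywhere.

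As $n$ is arbitrary, $V$ has Lebesgue spectrum of infinite multiplicity. In other words, it is equivalent to the bilateral shift of infinite multiplicity. Lemma 1 now proves Theorem B. ∎

## 5. Proof of Theorem C

### 5.1. The group

Let $G$ be the group of increasing piecewise linear homeomorphisms of $[0,\infty)$ that have rational slopes, rational breakpoints, and only finitely many breakpoints in each bounded interval. It is an uncountable relative of Thompson's group $F$. Its elements permute the nonnegative rationals.

A *segment* is the restriction of an element of $G$ to an interval $[0,x]$, where $x>0$ is rational. There are countably many segments. For a segment $s$, let $[s]$ be the set of elements of $G$ extending $s$. Give $G$ the topology with basis the sets $[s]$.

Let $V_x$ be the pointwise stabilizer of $[0,x]$. Then
$$gV_x=\big[g|_{[0,x]}\big],\qquad gV_xg^{-1}=V_{g(x)}.$$
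So this is a Hausdorff group topology, in which the open subgroups $V_x$ form a basis at the identity.

The map
$$g\mapsto\big(g|_{[0,n]},\ g^{-1}|_{[0,n]}\big)_{n\ge1}$$
embeds $G$ homeomorphically in a countable product of countable discrete spaces. Its image is closed: a limit point consists of two coherent sequences of segments whose unions are mutually inverse maps of $[0,\infty)$.

Thus $G$ is a Polish group with a basis of open subgroups at the identity. By [2, Theorem 1.5.1], it is isomorphic to a closed subgroup of $S_\infty$.

### 5.2. Moving a compact set into a dense open set

A *state* is a pair $(u,v)$ of segments. If their domains are $[0,x]$ and $[0,y]$, its *corner* is $(x,y)$. A state *sends $p\in G$ into* a set $U$ if
$$gph^{-1}\in U\qquad\text{for all }h\in[u],\ g\in[v].$$
This property persists when $u$ and $v$ are extended.

The next lemma says that a dense open set can be reached while moving the corner only to a prescribed point of the graph of $p$. That point does not depend on the open set.

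**Lemma 5.** *Let $(u,v)$ be a state with corner $(x,y)$, and let $U\subseteq G$ be dense and open. Let $p\in G$, and let $x'>x$ be rational with $p(x')>y$. Then $(u,v)$ extends to a state with corner $(x',p(x'))$ that sends into $U$ every element agreeing with $p$ on $[0,x']$.*

*Proof.* Choose a rational $\xi\in(x,x')$ with $p(\xi)>y$. Extend $u$ and $v$ to segments $u_1$ and $v_1$ with domains $[0,\xi]$ and $[0,p(\xi)]$. Then $s=v_1pu_1^{-1}$ is a segment with domain $[0,u_1(\xi)]$.

Since $U$ is dense and open, $s$ extends to a segment $s'$ with $[s']\subseteq U$ and domain $[0,M]$, where $M>u_1(\xi)$. Extend $u_1$ to $u'$ by mapping $[\xi,x']$ linearly onto $[u_1(\xi),M]$. Put
$$v'=s'u'p^{-1}\qquad\text{on }[0,p(x')].$$
This is a segment extending $v_1$.

If $h\in[u']$, $g\in[v']$, and $q$ agrees with $p$ on $[0,x']$, then $gqh^{-1}$ extends $s'$. Hence it lies in $U$. ∎

**Lemma 6.** *Let $K\subseteq G$ be compact and $U\subseteq G$ dense and open. Every state extends to one that sends every element of $K$ into $U$.*

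*Proof.* We may assume that $K$ is nonempty. Let $(x,y)$ be the corner of the given state. The function $p\mapsto p^{-1}(y)$ is locally constant, so it is bounded on $K$. Choose a rational $x_0>x$ with $p(x_0)>y$ for all $p\in K$.

By compactness, the elements of $K$ have only finitely many restrictions to $[0,x_0+1]$. Choose representatives $p_1,\dots,p_k\in K$, ordered so that
$$p_1(x_0)\le p_2(x_0)\le\dots\le p_k(x_0).$$
There are rationals $x_0<x_1<\dots<x_k=x_0+1$ such that
$$y<p_1(x_1)<p_2(x_2)<\dots<p_k(x_k).$$
Indeed, choose them in decreasing order of index. Once $x_{i+1}>x_0$ is chosen, we have $p_i(x_0)\le p_{i+1}(x_0)<p_{i+1}(x_{i+1})$. So any rational $x_i>x_0$ sufficiently close to $x_0$ will do.

The points $(x_i,p_i(x_i))$ increase strictly in both coordinates. We can therefore apply Lemma 5 successively to $(p_1,x_1),\dots,(p_k,x_k)$. Each element of $K$ agrees with some $p_i$ on $[0,x_0+1]\supseteq[0,x_i]$, so the final state sends it into $U$. ∎

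### 5.3. Conclusion

Let $K$ be compact, and let $B\supseteq\bigcap_nU_n$ with each $U_n$ dense and open. By Lemma 6, there is an increasing sequence of states $(u_n,v_n)$ such that the $n$th sends every element of $K$ into $U_n$. By extending further at each step, we may also arrange that the domains and ranges of $u_n$ and $v_n$ contain $[0,n]$.

Then $h=\bigcup_nu_n$ and $g=\bigcup_nv_n$ belong to $G$, and $gKh^{-1}\subseteq B$. This is the main assertion of Theorem C.

Every Borel probability measure on $G$ gives positive mass to some compact set. It therefore gives positive mass to a two-sided translate of any given comeager Borel set. So no comeager set is Haar null, which proves (2) and (3).

Finally, a nonmeager Borel set is comeager in some nonempty open set. The union of suitable countably many translates of it is then comeager. If the set were Haar null, this union would be Haar null as well, which is impossible. This proves (1). ∎

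## References

1. T. Banakh, *A Polish group containing a Haar null $F_\sigma$-subgroup that cannot be enlarged to a Haar null $G_\delta$-set*, arXiv:1604.00150.
2. H. Becker and A. S. Kechris, *The Descriptive Set Theory of Polish Group Actions*, Cambridge University Press, 1996.
3. J. P. R. Christensen, *On sets of Haar measure zero in abelian Polish groups*, Israel J. Math. 13 (1972), 255–260.
4. M. P. Cohen and R. R. Kallman, *Openly Haar null sets and conjugacy in Polish groups*, Israel J. Math. 215 (2016), 1–30.
5. U. B. Darji, M. Elekes, K. Kalina, V. Kiss and Z. Vidnyánszky, *The structure of random automorphisms of countable structures*, arXiv:1705.07593.
6. U. B. Darji, M. Elekes, K. Kalina, V. Kiss and Z. Vidnyánszky, *The structure of random homeomorphisms*, arXiv:1705.01884.
7. U. B. Darji, M. Elekes, K. Kalina, V. Kiss and Z. Vidnyánszky, *The structure of random automorphisms of the rational numbers*, arXiv:1808.07466; *The structure of random automorphisms of the random graph*, arXiv:1808.06121.
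8. R. Dougherty and J. Mycielski, *The prevalence of permutations with infinite cycles*, Fund. Math. 144 (1994), 89–94.
9. M. Elekes and D. Nagy, *Haar null and Haar meager sets: a survey and new results*, arXiv:1606.06607.
10. M. Elekes and Z. Vidnyánszky, *Haar null sets without $G_\delta$ hulls*, Israel J. Math. 209 (2015).
11. M. Foreman and B. Weiss, *An anti-classification theorem for ergodic measure preserving transformations*, J. Eur. Math. Soc. 6 (2004).
12. N. A. Friedman and D. S. Ornstein, *On isomorphism of weak Bernoulli transformations*, Adv. Math. 5 (1970), 365–394.
13. P. R. Halmos, *In general a measure preserving transformation is mixing*, Ann. of Math. 45 (1944).
14. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
15. D. Nagy, *Low-complexity Haar null sets without $G_\delta$ hulls in $\mathbb Z^\omega$*, arXiv:1610.06741.
16. D. S. Ornstein, *Two Bernoulli shifts with infinite entropy are isomorphic*, Adv. Math. 5 (1970), 339–348.
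17. D. S. Ornstein, *Factors of Bernoulli shifts are Bernoulli shifts*, Adv. Math. 5 (1970), 349–364.
18. D. S. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale University Press, 1974.
19. V. A. Rokhlin, *A "general" measure-preserving transformation is not mixing*, Dokl. Akad. Nauk SSSR 60 (1948).
20. P. C. Shields, *The Ergodic Theory of Discrete Sample Paths*, American Mathematical Society, 1996.
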